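# Nonlinear stability of inviscid roll waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that spectrally stable roll waves of the inviscid Saint-Venant equations are nonlinearly stable. Small perturbations generate global solutions, create no new shocks, and converge to a nearby train of roll waves that is in general not periodic. Integrable perturbations converge at the rate $t^{-1/4}$. The same holds around any non-periodic train whose gaps lie in a compact set of stable periods. We also prove the high-frequency stability condition for all roll waves, and full spectral stability for an open set of waves near Froude number $2$. For these waves the nonlinear result is unconditional.

## 1. Introduction

Shallow water on an incline is modelled by
$$h_t+(hu)_x=0,\qquad (hu)_t+\Big(hu^2+\frac{h^2}{2F^2}\Big)_x=h-|u|u. \tag{1}$$
For $F>2$ uniform flow is unstable. Dressler [4] constructed the *roll waves* that replace it: periodic traveling waves with one shock and one sonic point per period.

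### Previous results

- For *viscous* roll waves, spectral stability implies nonlinear stability (Johnson–Zumbrun–Noble [10], Johnson–Noble–Rodrigues–Zumbrun [9]).
- For (1), Noble [13] proved short-time persistence and partial spectral results.
- Johnson, Noble, Rodrigues, Yang and Zumbrun [8] introduced the Evans–Lopatinsky determinant and computed the stability diagram numerically. They showed that $\lambda=0$ is an eigenvalue for *every* Floquet exponent.
- Yang and Zumbrun [15] treated profiles with a single shock for $F<2$, and list nonlinear stability of roll waves as open. For scalar balance laws, periodic waves are always unstable [5].
- Rodrigues and Zumbrun [14] proved *linear* damping estimates for roll waves under a high-frequency condition $I<1$, which had been checked only numerically. Bärlin [1] mentions the nonlinear version as a prospective application of his method.

To our knowledge, no large-time nonlinear stability result was known for these waves, and none of them had been proved spectrally stable.

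### Results

Fix $F>2$ and set $c=1+1/F$. Up to scaling, Dressler's profile is
$$H'=\frac{F^2H^2-(2F+1)H+1}{H^2+H+1},\qquad H(0)=1,\qquad U=c-\frac1{FH}.$$
The function $H(y)$ is increasing on $\mathbb R$, and $H>1/F$, so $U>0$. Put
$$N=H-U^2,\qquad \Pi=F^{-2}(1/H+H^2/2).$$
Then $\Pi'=N$, and $N$ has the sign of $y$, with a simple zero at $0$. For each $L>0$ there are unique $a(L)<0<b(L)$ with $b-a=L$ and $\Pi(a)=\Pi(b)$. We write $f_a=f(a)$, $f_b=f(b)$ and $\{f\}=f_b-f_a$.

Take points $\bar\gamma_j$, $j\in\mathbb Z$, with *gaps* $\bar L_j=\bar\gamma_{j+1}-\bar\gamma_j$ in a compact subset of $(0,\infty)$. The associated *train* is
$$\bar w=(H,U)(x-\bar\gamma_j)\quad\text{on }(\bar x_{j-1},\bar x_j),\qquad \bar x_j=\bar\gamma_j+b(\bar L_j).$$
Then $\bar w(x-ct)$ solves (1) with Lax 2-shocks. Constant gaps give Dressler's periodic waves.

Let $\mathbf w$, $\mathbf f$, $\mathbf s$ be the conserved variables, flux and source of (1) along the profile, and let $\mathbf A=D\mathbf f-c$. Let $w_\lambda\ne0$ be an analytic family of solutions of $\lambda w+(\mathbf Aw)'=D\mathbf s\,w$ that are analytic at $y=0$. The determinant of [8] is
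$$\Delta(\lambda,\xi)=\det\big(\{\lambda\mathbf w-\mathbf s\},\ (\mathbf Aw_\lambda)_b-e^{i\xi L}(\mathbf Aw_\lambda)_a\big)=\lambda\hat\Delta(\lambda,\xi).$$

**Definition.** The period $L$ is *stable* if:

- **(S1)** $\hat\Delta(\lambda,\xi)\neq0$ for $\operatorname{Re}\lambda\ge0$, $|\xi|\le\pi/L$, $(\lambda,\xi)\ne(0,0)$;
- **(S2)** $\partial_\lambda\hat\Delta(0,0)\ne0$, and the root $\lambda_1(\xi)$ through the origin satisfies $\operatorname{Re}\lambda_1''(0)<0$.

A *state* $w=(h,u)$ is a function that is $C^\infty$ on each closed cell $[x_{j-1},x_j]$ of a partition of $\mathbb R$. It is *compatible* if the Rankine–Hugoniot conditions and all their time derivatives, computed from (1), hold at each $x_j$. For example, a train plus a small smooth function vanishing near the shocks is compatible.

Let $\Psi$ be piecewise affine with $\Psi(\bar x_j)=x_j$, and set
$$\operatorname{dist}^j=\|w\circ\Psi-\bar w\|_{H^2(\bar x_{j-1},\bar x_j)}+\|\Psi'-1\|_{L^\infty(\bar x_{j-1},\bar x_j)},\qquad \operatorname{dist}_p(w,\bar w)=\|(\operatorname{dist}^j)_j\|_{\ell^p}.$$
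This is a space-modulated distance in the sense of [9]. It controls shapes, cell lengths and shock speeds, but not absolute shock positions.

**Theorem A.** *Let $\mathcal K$ be a compact set of stable periods. There are $\varepsilon,C>0$ such that the following holds. Let $\bar w$ be a train with all gaps in $\mathcal K$, and let $w_0$ be a compatible state. Put $\mathcal N_p=\operatorname{dist}_p(w_0,\bar w)$, and assume $\mathcal N_2\le\varepsilon$.*

1. *The solution of (1) is global and piecewise smooth. Its only discontinuities are the Lax shocks issuing from the $x_j$, and $\operatorname{dist}_2(w(t),\bar w)\le C\mathcal N_2$ for all $t\ge0$.*
2. *There is a train $w^\infty$ with $\operatorname{dist}_2(w^\infty,\bar w)\le C\mathcal N_2$ and $\operatorname{dist}_\infty(w(t),w^\infty)\to0$.*
3. *If $\mathcal N_1\le\varepsilon$, then $\operatorname{dist}_2(w(t),w^\infty)\le C\mathcal N_1(1+t)^{-1/4}$.*

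One cannot take $w^\infty=\bar w$ in general, because every nearby train is itself a solution.

**Theorem B.**

1. *The high-frequency index satisfies $I<1$ for all $F>2$ and $L>0$.*
2. *Let $L_*=2\log(1+\sqrt2)$. There is $L^*>L_*$ such that every compact subset of $(L_*,L^*)$ consists of stable periods once $F-2>0$ is small enough.*

### Method

Our treatment of derivative loss resembles an idea of Haragus, Johnson, Perkins and de Rijk [6], which builds on [3]. They follow a perturbation in two coordinate systems at once. In modulated coordinates the linear theory is effective, but derivatives are lost. In the original coordinates no derivative is lost, but the estimates do not close by themselves. Mean value inequalities connect the two descriptions.

Here the analogue of the first description is in §3 and that of the second is in §4, where we use Zumbrun's forward-modulated variant [16]. The unmodulated perturbation does not decay at all in our problem, so we arrange that it enters only as a small coefficient.

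Two further ingredients handle the infinite-dimensional kernel. First, information passes through the train in only one direction, so each shock has a scalar transfer function, as in the string stability of car-following models [2]. Second, the modulation (Whitham) system of [8] has a Riemann invariant and an entropy, which we make accurate enough to control the exact solution for all time.

We use one external result, the classical local theory of a Lax shock ([11, 12], and [7] for $H^2$ bounds). By finite speed of propagation it applies to each shock separately, and gives:

**(LT)** Suppose a compatible state has only Lax 2-shocks and cellwise $H^2$ norms at most $M$. Suppose $h$, $u$, the cell lengths and the margins in the Lax inequalities are at least $1/M$. Then there is a unique piecewise smooth solution on $[0,t_*(M)]$, with cellwise $H^2$ norms at most $C(M)$.

Constants in §§2–6 depend only on $F$ and $\mathcal K$.

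## 2. The linear problem for one shock

### 2.1 Identities

In the Riemann invariants $r^\pm=u\pm2\sqrt h/F$, system (1) reads
$$\partial_tr^\pm+\mu^\pm(r)\partial_xr^\pm=S(r),\qquad \mu^\pm(r)=\tfrac34r^\pm+\tfrac14r^\mp,\qquad S=1-u^2/h.$$
Let $\phi^\pm=U\pm2\sqrt H/F$. By scaling, $\phi_\kappa(y)=\kappa\phi(y/\kappa^2)$ is a profile of speed $c\kappa$. The linearization about $\phi$ is $\partial_t+\mathcal L$, where $\mathcal L=\operatorname{diag}(\alpha^\pm)\partial_y+B$ and
$$\alpha^\pm=(\pm\sqrt H-1/H)/F,\qquad (Bv)^\pm=\mu^\pm(v)(\phi^\pm)'-dS(\phi)v.$$
Here $\alpha^-<0$, while $\alpha^+$ vanishes only at $0$, with $(\alpha^+)'(0)>0$. Also $(\phi^-)'(0)=0<(\phi^+)'(0)$.

Set $\beta=\phi^+(0)/(\phi^+)'(0)$ and $G=\phi-(2y+\beta)\phi'$. Differentiating the profile equation in $y$ and in $\kappa$, and evaluating at $0$, gives
$$\mathcal L\phi'=0,\quad \mathcal LG=c\phi',\quad B^{++}(0)=0,\quad G^+(0)=0,\quad G^-(0)=1-2/F. \tag{2}$$

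Across a shock of speed $\sigma$, the fluxes $\mathcal M=h(u-\sigma)$ and $\mathcal P=h(u-\sigma)^2+h^2/(2F^2)$ are continuous. At $(r,\sigma)=(\kappa\phi(y),c\kappa)$ they equal $-\kappa^3/F$ and $\kappa^4\Pi(y)$. At $(\phi,c)$ their $\sigma$-derivatives are $-H$ and $2/F$, and their $r$-differentials are
$$m(v)=\tfrac F2\sqrt H\,(\alpha^+v^+-\alpha^-v^-),\qquad P(v)=\tfrac F2\sqrt H\,\big((\alpha^+)^2v^+-(\alpha^-)^2v^-\big).$$
Differentiating along the family of profiles gives
$$m(\phi')=0,\quad P(\phi')=N,\quad m(G)=cH-\tfrac3F,\quad P(G)=4\Pi-\tfrac{2c}F-(2y+\beta)N. \tag{3}$$
With $\eta(v)=dh(\phi)v$, the linearized mass equation is $\eta(\mathcal Lv)=\partial_ym(v)$.

**Lemma 1.** *The function $\Gamma=B^{--}-\alpha^-\big(\log(\sqrt H(\alpha^-)^2)\big)'$ is positive.*

*Proof.* Put $n=H^{3/2}$. Then
$$B^{--}=\frac{3(1-n)H'}{4FH^2}+\frac UH+\frac{FU^2}{2n},\qquad -\alpha^-\big(\log(\sqrt H(\alpha^-)^2)\big)'=\frac{3(n-1)H'}{2FH^2}.$$
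Since $(n^2-1)H'=F^2H^2N$,
$$\Gamma=\frac{3F(H-U^2)}{4(1+n)}+\frac UH+\frac{FU^2}{2n}.$$
If $H\ge1$, then $H\ge U^2$. If $H<1$, then $\frac3{4(1+n)}<\frac1{2n}$. In both cases $\Gamma>0$. ∎

### 2.2 The transfer function

Let $\mathcal X$ be the space of $f$ that are $H^1$ on $(a,0)$ and on $(0,b)$ and satisfy $f^+(0\pm)=0$.

**Lemma 2.** *For $\operatorname{Re}\lambda>-\frac14(\alpha^+)'(0)$ and $f\in\mathcal X$, the equation $(\lambda+\mathcal L)v=f$ has a unique solution $v=J_\lambda f$ with $v=O(|y|^{1/2})$. The operator $J_\lambda:\mathcal X\to C[a,b]$ is analytic in $\lambda$.*

*Proof.* Consider $y>0$; the other side is the same. Integrate each component from $0$, treating the off-diagonal terms as sources. For $0<y'<y$, the integrating factor $\exp(-\int_{y'}^y(\lambda+B^{++})/\alpha^+)$ is $O((y/y')^{1/4})$. Moreover $|f^+(y)|\lesssim y^{1/2}\|f\|$.

With $n(y)=\sup_{0<y'\le y}y'^{-1/2}|v^+(y')|$, the integral equations give
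$$|v^-(y)|\lesssim y\big(\|f\|+y^{1/2}n(y)\big),\qquad n(y)\lesssim\|f\|+\int_0^yn.$$
This is a Volterra system. Its iteration converges locally uniformly in $\lambda$, and Gronwall's inequality gives uniqueness. ∎

Define
$$W_\lambda=G-\lambda J_\lambda G-\tfrac c\lambda\phi',\qquad \nu=\frac{\{N\}}{\{H\}}>0,\qquad A(y,\lambda)=(\lambda P+\nu m)(W_\lambda).$$
By (2), $(\lambda+\mathcal L)W_\lambda=0$. Any solution $w$ analytic at $0$ satisfies $\lambda w^+(0)+B^{+-}(0)w^-(0)=0$, as does $W_\lambda$. By Lemma 2, $w$ is therefore a multiple of $W_\lambda$. So we may take $w_\lambda$ to be $\lambda W_\lambda$, which equals $-c\phi'$ at $\lambda=0$.

In the variables $(h,hu-ch)$ we have $\{\lambda\mathbf w-\mathbf s\}=(\lambda\{H\},-\{N\})$ and $\mathbf Aw=(m,P)$. Hence
$$\hat\Delta=\{H\}\,(A_b-e^{i\xi L}A_a).$$
By (3), $A$ is analytic at $\lambda=0$, and
$$A_b(0)=A_a(0)=\nu(cH_a-3/F)-cN_a. \tag{4}$$
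The *transfer function* is $T=A_a/A_b$.

In the rest of this section, $z$ denotes a function equal to a constant $z_b$ on $(0,b]$ and a constant $z_a$ on $[a,0)$.

**Lemma 3.** *Let $\operatorname{Re}\lambda\ge0$ with $|\lambda|$ large. Suppose $V=zW_\lambda+J_\lambda f$ satisfies $\{\lambda P(V)+\nu m(V)\}=\lambda g$. Then $\|V\|_\infty\lesssim|z_a|+\|f\|+|g|$, and*
$$z_b=Ie^{-\lambda\int_a^b|\alpha^-|^{-1}}z_a+O\big(|z_a|/|\lambda|+\|f\|+|g|\big),\qquad I=\exp\Big(-\int_a^b\frac\Gamma{|\alpha^-|}\Big).$$

*Proof.* Put $k=B^{+-}\alpha^-/(\alpha^+-\alpha^-)$ and $\varphi=V^+-kV^-/\lambda$. Then $\varphi(0\pm)=0$. Since $B^{++}/\alpha^+$ is bounded,
$$\alpha^+\varphi'+(\lambda+B^{++})\varphi=f^++\frac{\alpha^+}\lambda\,O\big(|V^-|+|B^{-+}V^+|+|f^-|\big).$$
Integrate outward from $0$. The integrating factor is uniformly bounded for $\operatorname{Re}\lambda\ge0$, so
$$\|V^+\|_\infty\lesssim\|V^-\|_\infty/|\lambda|+\|f\|.$$
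Next, $Y=\sqrt H(\alpha^-)^2V^-$ satisfies
$$\alpha^-Y'+(\lambda+\Gamma)Y=O(|B^{-+}V^+|+|f^-|),\qquad \{Y\}=O\big(\|\alpha^+V^+\|_\infty+|\nu/\lambda|\,\|V^-\|_\infty+|g|\big).$$
Integrate leftward from $0-$ to $a$, cross the shock to $b$, and integrate leftward to $0+$. The integrating factors have modulus at most $1$, and the accumulated error is $O(\|V^-\|_\infty/|\lambda|+\|f\|+|g|)$. Since $V^-(0\pm)=G^-(0)z$, both claims follow. ∎

Thus $A_b\neq0$ and $T=Ie^{-\lambda\int|\alpha^-|^{-1}}+O(1/|\lambda|)$ for large $\lambda$. So $I$ is the index of [8, 14], and Lemma 1 proves **Theorem B(1)**.

**Lemma 4.** *The period $L$ is stable if and only if the following hold on $\operatorname{Re}\lambda\ge0$: $A_b\ne0$; $|T|<1$ for $\lambda\ne0$; and $\log T=-\tau\lambda+\tau_2\lambda^2+O(\lambda^3)$ with $\tau_2>0$. In that case $\tau>0$. The stable periods form an open set, and uniformly on $\mathcal K$,*
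$$1-|T(\lambda)|^2\ge c_0\min(1,\operatorname{Re}\lambda+|\lambda|^2),\qquad \operatorname{Re}\lambda\ge0. \tag{5}$$

*Proof.* Condition (S1) says that $A_b(0)\ne0$ and that $|A_a|\ne|A_b|$ on the connected set $\{\operatorname{Re}\lambda\ge0\}\setminus\{0\}$. By Lemma 3, the latter means $|A_a|<|A_b|$.

The numbers $\tau,\tau_2$ are real. Since $|T|<1$ for $\lambda>0$, we have $\tau\ge0$, and $\tau>0$ whenever $\tau_2>0$. The first part of (S2) says $\tau\neq0$, and then $\operatorname{Re}\lambda_1(\xi)=-\tau_2L^2\xi^2/\tau^3+O(\xi^3)$. This proves the equivalence.

Openness and (5) follow from the expansion near $0$, Lemma 3 near infinity, and compactness in between. ∎

### 2.3 The block system

The part of the solution between two consecutive sonic points will satisfy the following system, in which $\zeta=z_b-z_a$:
$$\begin{aligned}
&\partial_tv+\mathcal Lv+\dot z\,G=f,\qquad v|_{y=0}=0,\\
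&\{H\}s=\{m(v)\}+(cH_a-3/F)\zeta+g_1,\\
&d+\{P(v)\}+(4\Pi_b-2c/F)\zeta=g_2,\\
&\dot d=\{N\}s-cN_a\zeta-\{(2y+\beta)N\dot z\}+g_3 .
\end{aligned}\tag{6}$$
We regard as its input the function $p$ defined by $\dot p+p=\dot z_a$, $p(0)=0$.

Let $\mathsf m(L)=\int_a^bH$. Then $\mathsf M(L,\kappa)=\kappa^4\mathsf m(L/\kappa^2)$ is the mass per period of the wave with period $L$ and speed $c\kappa$. From $N_bb'=N_aa'$ and $b'-a'=1$ we get
$$H-\mathsf m'=N/\nu\qquad\text{at }y=a,b. \tag{7}$$
Put $e(y)=4\int_0^yH+\beta-(2y+\beta)\mathsf m'$, so that $\{e\}=\mathsf M_\kappa:=\partial_\kappa\mathsf M(L,1)$. Define
$$\mathsf e=\frac d\nu+\int_a^b\eta(v)\,dy+e_b\zeta .$$

**Proposition 5.** *Let $L\in\mathcal K$. Then $\mathsf M_\kappa=\tau(3/F-c\mathsf m')\ne0$. For a solution of (6) that is smooth on each side of $y=0$, set $\omega=\mathsf e/\mathsf M_\kappa$, and let $\mathcal R_0$ be the initial value of $\|v\|_{H^2}+|\zeta|+|d|$ (norms taken piecewise).*

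*(a) If the solution and sources are bounded on $[0,\infty)$, their Laplace transforms satisfy, for $\operatorname{Re}\lambda>0$,*
$$\Big|\hat\zeta-(T-1)\tfrac{1+\lambda}\lambda\hat p\Big|+\Big|\hat\omega-\big(\tfrac{1-T}{\tau\lambda}-1\big)\tfrac{1+\lambda}\lambda\hat p\Big|\lesssim\frac{\mathcal R_0}{|1+\lambda|}+\|(\hat f,\hat g)\|. \tag{8}$$

*(b) On any interval $[0,t_1]$, let $\mathcal R=\mathcal R_0+\|(f,g)\|_{L^2(0,t_1;\mathcal X\times\mathbb R^3)}$. Then*
$$\int_0^{t_1}\big(\|v\|_{L^2}^2+\zeta^2\big)\lesssim\int_0^{t_1}p^2+\mathcal R^2,\qquad \int_0^{t_1}(2\omega\zeta-\zeta^2)\ge\frac{c_0}2\int_0^{t_1}p^2-C\mathcal R^2. \tag{9}$$

*Proof.* **Step 1: the solution operator.** Subtract $z_a(0)$ from $z$, and subtract $e^{-t}$ times their initial values from $v,\zeta,d$. This leaves $p$ unchanged and adds to the sources $e^{-t}$ times an element of norm $O(\mathcal R_0)$. So we may assume zero initial data.

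Take Laplace transforms and omit the hats. Then $\lambda z_a=(1+\lambda)p$ and $v=J_\lambda f-\lambda zJ_\lambda G$. Put
$$V=v+zG-\tfrac c\lambda z\phi'=zW_\lambda+J_\lambda f.$$
By (3), the last three equations of (6) give
$$\{m(V)\}=\{H\}(s+cz_b)-g_1,\qquad \lambda\{P(V)\}=-\{N\}(s+cz_b)+\lambda g_2-g_3.$$
Eliminating $s$ leaves $\{\lambda P(V)+\nu m(V)\}=\lambda g_2-g_3-\nu g_1$. Equivalently,
$$A_b\zeta=\frac{A_a-A_b}\lambda(1+\lambda)p+\lambda g_2-g_3-\nu g_1-\{(\lambda P+\nu m)(J_\lambda f)\}.$$
These formulas solve the transformed system uniquely. The map $(p,f,g)\mapsto(v,\zeta,d)\in L^2\times\mathbb C^2$ is analytic on $\operatorname{Re}\lambda>0$. It is bounded for bounded $\lambda$ by (4) and Lemmas 2 and 4, and for large $\lambda$ by Lemma 3.

**Step 2: mass balance.** Suppose $f=g=0$. Since $\eta(G)=2H-(2y+\beta)H'$, (7) gives
$$\int_0^y\eta(G)=e(y)-(2y+\beta)N/\nu\qquad\text{at }y=a,b.$$
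Apply $\eta$ to the first equation of (6) and integrate over $(a,b)$. Using the second and fourth equations, we find
$$\dot{\mathsf e}=k_0\zeta-\mathsf M_\kappa\dot z_a,\qquad k_0=c\mathsf m'-3/F=A_b(0)/\nu\ne0.$$
Thus $\lambda\hat{\mathsf e}=\big(k_0\frac{T-1}\lambda-\mathsf M_\kappa\big)(1+\lambda)\hat p$. By Step 1, $\hat{\mathsf e}/\hat p$ is bounded as $\lambda\to0$, so $\mathsf M_\kappa=-k_0\tau$. This proves the first assertion and (8).

**Step 3: finite intervals.** By the Paley–Wiener theorem, a bounded analytic multiplier is causal. Its norm on $L^2(-\infty,t_1)$ is at most its supremum. Extend the solution smoothly past $t_1$ with compact support, keeping $v|_{y=0}=0$, and define the sources there by (6).

Step 1 now gives the first inequality in (9). It also shows that $(\zeta,\omega)$ differs by $O(\mathcal R)$ in $L^2(0,t_1)$ from $(\zeta^0,\omega^0)$, the result of applying the two multipliers in (8) to $p$. It remains to prove
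$$\int_{-\infty}^{t_1}\big(2\omega^0\zeta^0-(\zeta^0)^2\big)\ge c_0\int_{-\infty}^{t_1}p^2. \tag{10}$$

**Step 4: positivity.** Let $p$ be any real $L^2$ function with support bounded below. Put $Z=p+\int_{-\infty}^tp$ and $K=Z+\omega^0$. Then $Z+\zeta^0=T(\partial_t)Z$ and $\tau\dot K=-\zeta^0$. By (5), $|T|^2+c_0|\lambda/(1+\lambda)|^2\le1$. Therefore
$$\tau K(t_1)^2+\int_{-\infty}^{t_1}\big(2\omega^0\zeta^0-(\zeta^0)^2\big)=\int_{-\infty}^{t_1}\big(Z^2-(T(\partial_t)Z)^2\big)\ge c_0\int_{-\infty}^{t_1}p^2.$$
So (10) holds whenever $K(t_1)=0$.

Now $\hat K=\big(\lambda^{-1}+O((1+|\lambda|)^{-1})\big)\hat p$, which gives $K(t_1)=\int_{-\infty}^{t_1}p+O(\|p\|_{L^2})$. This linear functional of $p$ is unbounded in the $L^2$ norm, so its kernel is dense. Both sides of (10) are continuous in $L^2$, and (10) follows for all $p$. ∎

## 3. Modulation

Consider a solution on $[0,t_1]$ with uniformly bounded cellwise $H^2$ norms. Let $\delta$ be the supremum in time of $\operatorname{dist}_\infty(w(t),\bar w)$, computed with $C^1$ in place of $H^2$. Assume that $\delta$ is small.

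Then $S(r)$ has exactly one zero $\gamma_j(t)$ in cell $j$, and that zero is simple. Define
$$\kappa_j=u(\gamma_j,t),\qquad \Phi_j=\phi_{\kappa_j}(x-\gamma_j),\qquad v_j=r-\Phi_j\quad\text{on cell }j,$$
so that $v_j(\gamma_j,t)=0$. Set
$$z_j=\kappa_j-1,\qquad \zeta_j=\kappa_j-\kappa_{j+1},\qquad \theta_j=\dot\gamma_j-c\kappa_j,\qquad L_j=\gamma_{j+1}-\gamma_j .$$
We use three measures of size:
$$\begin{aligned}
D_j&=\|v_j\|_{H^2}+\|v_{j+1}\|_{H^2}+|\zeta_j|,\qquad D^2=\textstyle\sum_jD_j^2,\\
l_j&=\|v_j\|_{C^1}+\|v_{j+1}\|_{C^1}+|\zeta_j|\lesssim D_j,\\
\delta_j&=l_j+|z_j|+|L_j-\bar L_j|\lesssim\delta .
\end{aligned}$$
The first two vanish on every train of every speed. The third measures the unmodulated perturbation.

In each cell, componentwise and omitting $j$,
$$\partial_tv+\mu(r)\partial_xv=S(\Phi+v)-S(\Phi)-\mu(v)\partial_x\Phi+\theta\,\partial_x\Phi-\dot\kappa\,(\partial_\kappa\phi_\kappa)(x-\gamma). \tag{11}$$
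At $x=\gamma$ the two components read $\theta\,\partial_xr^+=\phi^+(0)\dot\kappa$ and $\phi^-(0)\dot\kappa=(2\kappa/F+\theta)\partial_xv^-$. Hence
$$|\dot\kappa_j|+|\theta_j|\lesssim\|v_j\|_{C^1},\qquad \theta_j=\beta\kappa_j\dot\kappa_j+O(\|v_j\|_{C^1}^2). \tag{12}$$

At the shock $x_j$, put
$$b_j=\frac{x_j-\gamma_j}{\kappa_j^2},\qquad a_j=\frac{x_j-\gamma_{j+1}}{\kappa_{j+1}^2},\qquad s_j=\dot x_j-c\kappa_j,\qquad d_j=\Pi(b_j)-\Pi(a_j).$$
Continuity of $\mathcal M$ gives $|s_j|\lesssim l_j$, and then continuity of $\mathcal P$ gives $|d_j|\lesssim l_j$. Moreover $L_j=\kappa_j^2b_j-\kappa_{j+1}^2a_j$, and $(a,b)\mapsto(b-a,\Pi(b)-\Pi(a))$ is a local diffeomorphism. It follows that
$$|a_j-a(\bar L_j)|+|b_j-b(\bar L_j)|\lesssim\delta_j.$$

A simple zero depends in a Lipschitz way on the function. Applying the mean value theorem to the smooth profiles, we therefore obtain
$$\delta_j+D_j\lesssim\operatorname{dist}^j+\operatorname{dist}^{j+1},\qquad \operatorname{dist}^j\lesssim\delta_{j-1}+\delta_j+D_j. \tag{13}$$

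**Lemma 6.** *Let $a=a(\bar L_j)$ and $b=b(\bar L_j)$. Map $[0,b]$ affinely onto $[\gamma_j,x_j]$, and $[a,0]$ onto $[x_j,\gamma_{j+1}]$. Let $v$ be the pullback of $v_j$ and $v_{j+1}$. Then (6) holds with $(z_b,z_a,s,d)=(z_j,z_{j+1},s_j,d_j)$, and*
$$\|f\|_{\mathcal X}+|g|\lesssim\delta_jD_j .$$

*Proof.* The affine maps have slopes $1+O(\delta_j)$ and velocities $c+O(\delta_j)$. So the transport coefficient in (11) becomes $\alpha^\pm+O(\delta_j)$ in $C^1$. By (12), the right side of (11) becomes $-Bv-\dot zG+O(\delta_jD_j)$ in $H^1$. This bounds $f$ in $H^1$. The equation itself forces $f^+(0\pm)=0$, because $v$, $\alpha^+$ and $G^+$ vanish at $0$.

For the second and third equations, expand $\mathcal M$ and $\mathcal P$ about $(\Phi_j,c\kappa_j)$ on the left of the shock and about $(\Phi_{j+1},c\kappa_{j+1})$ on the right. The increments in speed are $s_j$ and $s_j+c\zeta_j$. Equating the two sides gives these equations with remainders $O(\delta_jl_j)$.

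The fourth equation follows from $\Pi'=N$, (12), and
$$\tfrac d{dt}(\kappa_j^2b_j)=s_j-\theta_j,\qquad \tfrac d{dt}(\kappa_{j+1}^2a_j)=s_j+c\zeta_j-\theta_{j+1}.\qquad∎$$

Derivatives have been lost here: the sources involve $H^2$ norms, whereas (9) returns only $L^2$ norms.

## 4. Recovering the derivatives

We now work in the original coordinate $x$. Weights of the following kind were used for the linear problem in [14], and the diagonalization step appears in [1].

**Proposition 7.** *If $\delta$ is small and $D(0)<\infty$, then both sides below are finite, and*
$$\sum_j\sup_{[0,t_1]}D_j^2+\int_0^{t_1}D^2\lesssim D(0)^2+\int_0^{t_1}\sum_j\big(\|v_j\|_{L^2}^2+\zeta_j^2\big). \tag{14}$$

*Proof.* **Interior.** In cell $j$, evaluate all profile quantities at $y=x-\gamma_j$, and put
$$q^\pm=\partial_x^2v^\pm+\frac{B^{\pm\mp}}{\alpha^\pm-\alpha^\mp}\,\partial_xv^\mp.$$
Differentiate (11) twice. The added term cancels the off-diagonal coupling, and
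$$(\partial_t+\mu^\pm(r)\partial_x)q^\pm+\big(2(\alpha^\pm)'+B^{\pm\pm}\big)q^\pm=O(\delta|q|+l_j).$$
The energy $\int\Omega^\pm(q^\pm)^2$ therefore has damping coefficient $3(\alpha^\pm)'+2B^{\pm\pm}-\alpha^\pm(\log\Omega^\pm)'$. Choose
$$(\log\Omega^+)'=\frac{3(\alpha^+)'+2B^{++}-3(\alpha^+)'(0)}{\alpha^+},\qquad \Omega^-=e^{-\epsilon_1y}H|\alpha^-|^7.$$
The first quotient is smooth by (2). The damping coefficients are then $3(\alpha^+)'(0)$ and $2\Gamma+\epsilon_1\alpha^-$. By Lemma 1, both are positive for small $\epsilon_1>0$.

For $C_1$ large,
$$\mathcal F_j=\sum_\pm\int\Omega^\pm(q^\pm)^2+C_1\|v_j\|_{L^2}^2+\zeta_j^2\simeq\|v_j\|_{H^2}^2+\zeta_j^2 .$$
For $\delta$ small we obtain
$$\dot{\mathcal F}_j+c_1\mathcal F_j+O_j^{\rm left}+O_j^{\rm right}\le \mathrm{In}_j+Cl_j^2 . \tag{15}$$
Here $\mathrm{In}_j\ge0$ is the energy flux of $q^-$ entering at $x_j$. The terms $O_j\geq0$ are the outgoing fluxes: $q^+$ leaves at both ends, and $q^-$ leaves at the left end.

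**Shocks.** Eliminating $\sigma$ from the jump conditions leaves one smooth relation between the two traces of $r$. Since $\partial_\sigma\mathcal P=-2\mathcal M$ has no jump, its differential at the reference shock is $\{P(\cdot)\}$.

Differentiate this relation twice along the shock, and use the equations to convert time derivatives to space derivatives. The result says that the differential, applied to the traces of $(\mu^\pm-\sigma)^2\partial_x^2r^\pm$, equals a smooth function of the traces of $r$ and $\partial_xr$.

The same identity holds for the exact traveling shock of profile $\phi_{\kappa_j}$ whose left side is $\Phi_j$. Its right side differs from $\Phi_{j+1}$ by $O(|\zeta_j|+|d_j|)$ in $C^2$. Subtract the two identities. With $Y=\sqrt H(\alpha^-)^4q^-$, and with $b,a$ denoting the left and right traces, this gives
$$|Y_b|\le(1+C\delta)|Y_a|+C\big(|q^+_a|+|q^+_b|+l_j\big).$$
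The fluxes of $q^-$ on the two sides are $(1+O(\delta))e^{-\epsilon_1y}Y^2$ with $y=b,a$, and $e^{-\epsilon_1b}<e^{-\epsilon_1a}$. Take the free multiplicative constant in $\Omega^+$ large, and then take $\delta$ small. For some $\vartheta<1$ we get
$$\mathrm{In}_j\le\vartheta\,(O_j^{\rm right}+O_{j+1}^{\rm left})+Cl_j^2. \tag{16}$$

**Summation.** Repeat (15) with $\Omega^-$ cut off near $x_j$, so that no flux enters. This gives $\int_0^t(O_j^{\rm left}+O_j^{\rm right})\lesssim D_j(0)^2+\int_0^tD_j^2$. Then (15) and (16) give
$$\mathcal F_j(t)\lesssim D_j(0)^2+D_{j+1}(0)^2+\int_0^t(D_j^2+D_{j+1}^2).$$
Sum with weights $e^{-|j|/n}$, apply Gronwall's inequality, and let $n\to\infty$. This shows that all the sums converge.

Now sum (15) over $j$ using (16), and absorb the $l_j^2$ terms with $\|v\|_{C^1}^2\le\epsilon'\|v\|_{H^2}^2+C_{\epsilon'}\|v\|_{L^2}^2$. This bounds $\int\sum_j(\mathcal F_j+\mathrm{In}_j)$ by the right side of (14). Returning to (15) bounds $\sum_j\sup\mathcal F_j$. ∎

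## 5. Global existence and convergence

Let $M_j=\int_{\gamma_j}^{\gamma_{j+1}}h\,dx$. The mass flux $h(\dot\gamma_j-u)$ at $\gamma_j$ equals $\kappa_j^2(\kappa_j/F+\theta_j)$. Define the corrected length and mass
$$\tilde L_j=L_j+\tfrac\beta2(\kappa_j^2-\kappa_{j+1}^2),\qquad \tilde M_j=M_j+\tfrac\beta4(\kappa_j^4-\kappa_{j+1}^4).$$
Conservation of mass and (12) give
$$\tfrac d{dt}\tilde L_j=-c\zeta_j+O(D_j^2),\qquad \tfrac d{dt}\tilde M_j=-\tfrac3F\kappa_j^2\zeta_j+O(D_j^2). \tag{17}$$
The errors are $O(D_j^2)$ and not merely $O(\delta D_j)$. This will make them integrable in time.

The defect $\tilde M_j-\mathsf M(\tilde L_j,\kappa_{j+1})$ is a smooth function of $(\kappa_{j+1},b_j,\zeta_j,d_j,v)$. It vanishes when $(\zeta_j,d_j,v)=0$. At the reference point, with $a_1,b_1$ the variations of $a_j,b_j$, its differential is
$$(H_b-\mathsf m')b_1-(H_a-\mathsf m')a_1+e_b\zeta_j+\int_a^b\eta(v).$$
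By (7), this equals $\mathsf e$.

Since $\mathsf M_\kappa\ne0$, we can define $K_j$ near $1$ by $\tilde M_j=\mathsf M(\tilde L_j,K_j)$. With $\omega_j$ the quantity of Proposition 5 for block $j$, we then have
$$K_j=\kappa_{j+1}+\omega_j+O(\delta_jD_j). \tag{18}$$

Put $\tau(L,K)=\partial_\kappa\mathsf M/(3K^2/F-c\,\partial_L\mathsf M)$, evaluated at $(L,K)$. By Proposition 5, $\tau(L,1)$ is the positive number $\tau$ of Lemma 4. Equations (17) imply
$$\tau(\tilde L_j,K_j)\dot K_j=-\zeta_j+O(D_j^2).$$

**The Riemann invariant.** Let $\mathsf L(\rho,K)$ solve $\partial_K\mathsf L=c\,\tau(\mathsf L,K)$ with $\mathsf L(\rho,1)=\rho$. Define $\rho_j$ by $\tilde L_j=\mathsf L(\rho_j,K_j)$. Then
$$\dot\rho_j=O(D_j^2),\qquad |L_j-\rho_j|\lesssim|z_j|+D_j. \tag{19}$$

**The entropy.** Define
$$\mathcal E_j=\int_1^{K_j}2(k-1)\,\tau(\mathsf L(\rho_j,k),k)\,dk\simeq(K_j-1)^2.$$
By (18) and (19), $\dot{\mathcal E}_j=-2(z_{j+1}+\omega_j)\zeta_j+O(\delta D_j^2)$. Equivalently,
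$$\dot{\mathcal E}_j+(2\omega_j\zeta_j-\zeta_j^2)=z_{j+1}^2-z_j^2+O(\delta D_j^2). \tag{20}$$

Let $E=\sum_j(z_j^2+D_j^2)$. By (13), $E(0)\lesssim\mathcal N_2^2$, and $E$ stays finite by Proposition 7 and (12). Integrate (20) in time and sum over $j$. The $z^2$ terms telescope, so (9) and Lemma 6 give
$$\sum_j\mathcal E_j(t_1)+\int_0^{t_1}\sum_j\big(\|v_j\|_{L^2}^2+\zeta_j^2\big)\lesssim E(0)+\delta\int_0^{t_1}D^2.$$
Combine this with (14). For $\delta$ below a fixed $\delta_0$, the last term is absorbed. Since $|z_{j+1}|\lesssim|K_j-1|+D_j$, and since any time may serve as the initial time, we conclude that
$$E(t_1)+\sum_j\sup_{[t_0,t_1]}D_j^2+\int_{t_0}^{t_1}D^2\lesssim E(t_0),\qquad 0\le t_0\le t_1. \tag{21}$$

**Proof of Theorem A(1).** Estimates (13), (19) and (21) give $\operatorname{dist}_2(w(t),\bar w)\le C\mathcal N_2$ as long as $\delta\le\delta_0$. For small $\varepsilon$ this implies $\delta\le\delta_0/2$.

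By (LT), the solution continues for a further fixed time with bounded cellwise $H^2$ norms. These bounds and the equation make $w\circ\Psi$ Lipschitz in time with values in $H^1$. It is therefore continuous with values in $C^1$, uniformly in $j$. So the condition $\delta\le\delta_0$ persists, and the solution is global. ∎

**Proof of Theorem A(2).** Let $R_j(t)=\int_t^\infty D_j^2$. By (19), $\rho_j(t)$ has a limit $L_j^\infty$, and $|\rho_j(t)-L_j^\infty|\lesssim R_j(t)$. Let $w^\infty$ be a train with these gaps. Then $\operatorname{dist}_2(w^\infty,\bar w)\lesssim\mathcal N_2$.

By Lemma 4, the $L_j^\infty$ lie in a fixed compact neighborhood of $\mathcal K$ consisting of stable periods. From now on we use $w^\infty$ as the reference train, so that
$$\delta_j\lesssim|z_j|+D_j+R_j,\qquad \sum_jR_j(t)\lesssim E(t). \tag{22}$$
By (14), $\sup_{t'\ge t}D(t')^2\lesssim D(t)^2+\int_t^\infty D^2$. Since $D\in L^2(0,\infty)$, it follows that $D(t)\to0$. Hence
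$$\sup_jz_j^2\le2\|z\|_{\ell^2}\|\zeta\|_{\ell^2}\to0.$$
Also $\sum_jR_j(t)\to0$. Now (13) and (22) give the claim. ∎

## 6. The decay rate

We prove Theorem A(3). Let $T_j$ and $\tau_j$ correspond to the period $L_j^\infty$, and put $Q_j=z_j^2+D_j^2+R_j$.

Define $\ell_j(t)$ by adding to $(\tilde L_j-L_j^\infty)/c$ the integral over $(t,\infty)$ of $c^{-1}$ times the first error term in (17). Then $\dot\ell_j=-\zeta_j$ exactly. Expanding $\tilde L_j=\mathsf L(\rho_j,K_j)$ and using (18) gives
$$\ell_j=\tau_j(z_{j+1}+\omega_j)+n_j,\qquad |n_j|\lesssim Q_j.$$
Let $\mathbf n_j$ consist of $n_j$ and the sources $(f,g)$ of block $j$. By Lemma 6 and (22), $\|\mathbf n_j(t)\|\lesssim Q_j(t)$. Put $\iota_j=|z_j(0)|+D_j(0)+R_j(0)$, so that $\sum_j\iota_j\lesssim\mathcal N_1$.

In block $j$ we have $\hat p=(\lambda\hat z_{j+1}-z_{j+1}(0))/(1+\lambda)$. For $|\lambda|\ge1$, use the estimate for $\hat\zeta$ in (8). For $|\lambda|\le1$, use $\hat\zeta_j=\ell_j(0)-\lambda\hat\ell_j$ and the estimate for $\hat\omega$. Together these give
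$$|\hat z_j-T_j\hat z_{j+1}|\lesssim\frac{\iota_j+|\lambda|\,\|\hat{\mathbf n}_j\|}{1+|\lambda|}.$$
Iterate in $j$. Young's inequality and (5) yield
$$\|\hat z(\lambda)\|_{\ell^2}\lesssim\min(1,\operatorname{Re}\lambda+|\lambda|^2)^{-1/2}\sum_j\frac{\iota_j+|\lambda|\,\|\hat{\mathbf n}_j(\lambda)\|}{1+|\lambda|}.$$
On the line $\operatorname{Re}\lambda=2^{-n}$, Plancherel's theorem and Minkowski's inequality give
$$\|e^{-t/2^n}z\|_{L^2_t\ell^2}\lesssim2^{n/4}\mathcal N_1+\sum_j\|e^{-t/2^n}Q_j\|_{L^2_t}. \tag{23}$$

Let $I_i=[2^i-1,2^{i+1}-1]$ and $E_i=E(2^i-1)$. By (21) and (12),
$$\|z\|_{L^2(I_i;\ell^2)}^2\lesssim2^iE_i,\qquad \sum_j\sup_{I_i}z_j^2\le E_i+2\|z\|_{L^2(I_i;\ell^2)}\|\dot z\|_{L^2(I_i;\ell^2)}\lesssim2^{i/2}E_i.$$
The Cauchy–Schwarz inequality gives $\sum_j\|z_j^2\|_{L^2(I_i)}\lesssim2^{3i/4}E_i$. By (21) and (22), the terms $D_j^2$ and $R_j$ contribute $O(E_i)$ and $O(2^{i/2}E_i)$. Hence
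$$\sum_j\|Q_j\|_{L^2(I_i)}\lesssim2^{3i/4}E_i.$$

Put $\mathcal A_n=\max_{i\le n}2^{i/4}E_i^{1/2}$. Since $E_i\lesssim E_n$ for $i>n$, the last term of (23) is at most a constant times
$$\sum_ie^{-2^{i-n}}2^{3i/4}E_i\lesssim2^{n/4}\mathcal A_n^2.$$
On the other hand, (21) gives
$$2^nE_{n+1}\lesssim\int_{I_n}E\lesssim\|e^{-t/2^n}z\|_{L^2_t\ell^2}^2+E_0.$$
Therefore $\mathcal A_{n+1}\le\max\big(\mathcal A_n,\,C(\mathcal N_1+\mathcal A_n^2)\big)$, and $\mathcal A_0\le C\mathcal N_1$. For small $\mathcal N_1$, induction gives $\mathcal A_n\le2C\mathcal N_1$.

Thus $E(t)\lesssim\mathcal N_1^2(1+t)^{-1/2}$, and (13) and (22) complete the proof. ∎

## 7. Stable waves near onset

We prove Theorem B(2). Let $\epsilon=1-2/F$ and $\lambda=\epsilon\Lambda$, with $\operatorname{Re}\Lambda\ge0$, and take $L$ near $L_*$. In this section $x$ denotes the rescaled depth, defined by $H=1+\frac43\epsilon x$. Then
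$$\frac{dx}{dy}=1+x+O(\epsilon),\qquad N=\tfrac43\epsilon^2x\,(1+x+O(\epsilon)),\qquad \nu=\epsilon+O(\epsilon^2).$$
At $\epsilon=0$ the endpoints are $x_b=X$ and $x_a=-X$, where $X=\tanh(L/2)$. The period $L_*$ corresponds to $X=1/\sqrt2$.

**Large $\Lambda$.** Consider the proof of Lemma 3 with $f=g=0$. The functions $k$ and $B^{++}/\alpha^+$ are smooth in $(H,F)$ near $(1,2)$, so its constants are uniform in $\epsilon$. The terms to be absorbed and the errors for $Y$ all carry a factor $B^{-+}$, $\alpha^+$ or $\nu$. Each of these is $O(\epsilon)$; for the first, note that
$$B^{-+}=\tfrac14(\phi^-)'+U/H-FU^2/(2H^{3/2}).$$
So $|T|\le I+C/|\Lambda|$ for $|\Lambda|\ge C$. Since $I\to e^{-2L}$, there is $\Lambda_0$, independent of $\epsilon$, such that $A_b\neq0$ and $|T|\le\frac12$ for $|\Lambda|\ge\Lambda_0$.

**Bounded $\Lambda$.** Regard $m=m(W_\lambda)/\epsilon$ as a function of $H$; it equals $1$ at $H=1$. The linearized mass equation gives the depth perturbation as $-H'm_H/\lambda$. Substituting this in the momentum equation gives
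$$NH'm_{HH}+\frac{2\lambda H'}{FH}m_H=\lambda\Big(\lambda+\frac{2H'}{FH^2}+\frac{2U}H\Big)m,\qquad \frac A\epsilon=\nu m-Nm_H-\frac{2\lambda m}{FH}.$$
At $\epsilon=0$ these reduce to
$$x(1+x)^2m_{xx}+\Lambda\big((1+x)m_x-2m\big)=0,\qquad -A/\epsilon^2=(\Lambda-1)m+x(1+x)m_x. \tag{24}$$
In the Frobenius recursion the factor $\Lambda$ cancels at the first step, and no later denominator vanishes. So $m$ is analytic in $(\epsilon,\Lambda)$ up to $\epsilon=0$. By (4) we can write
$$-A_{a,b}/\epsilon^2=A_0+\Lambda\Theta_{a,b},$$
where $\Theta_{a,b}$ is analytic in $(\epsilon,L,\Lambda)$ and real for real $\Lambda$. At $\epsilon=\Lambda=0$ we have $m=1+2x$, so $A_0=2X^2-1$ at $\epsilon=0$.

**Claim.** *At $\epsilon=0$ and $X=1/\sqrt2$, we have $\operatorname{Re}\Theta_b>2.05$ and $|\Theta_a|<1.8$.*

*The bound on $\Theta_b$.* Put $\varpi=x/(1+x)$ and $m=(1+x)n(\varpi)$. Equation (24) becomes $\varpi(1-\varpi)n''+\Lambda(1-\varpi)n'=\Lambda n$. Hence $n=\sum n_k\varpi^k$, with
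$$n_0=n_1=1,\qquad n_k=\prod_{i=1}^{k-1}\frac{\Lambda+i(i-1)/(i+1)}{\Lambda+i}.$$
Since $i(i-1)/(i+1)\le i-1$, we have $|n_k/\Lambda|\le|\Lambda+k-1|^{-1}$ for $k\ge2$. At $x=X$,
$$\Theta_b=1+2X+(1+X)\sum_{k\ge2}\frac{n_k}\Lambda(\Lambda+k-1+X)\,\varpi^k.$$
The term $k=2$ has positive real part. The remaining terms have total modulus at most $(1+X)(1+X/2)\varpi^3/(1-\varpi)<X^3$. So $\operatorname{Re}\Theta_b>1+2X-X^3>2.05$.

*The bound on $\Theta_a$.* Write $m_{xx}=\frac{2\Lambda}{1+\Lambda}\psi$, so that $\psi(0)=1$. Differentiating the equation in (24) twice gives
$$\big(x^2(1+x)^4|\varpi|^\Lambda\psi_x\big)_x=-x(1+x)^2(4+6x)|\varpi|^\Lambda\psi.$$
Let $\psi_*=\max_{[-X,0]}(1+x)^2|\psi|$ and $\upsilon=(-\frac23-x)_+\le0.0405$. We have
$$\int_x^0|x'|\,|4+6x'|\,dx'\le2x^2(1+x)+9x^2\upsilon^2.$$
Since $|\varpi|$ increases with $|x|$, it follows that
$$|\psi_x|\le\psi_*\big(2(1+x)^{-3}+9\upsilon^2(1+x)^{-4}\big).$$
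Using $(1-X)^{-4}<136$, we integrate to get $|\psi|\le1+\psi_*\big((1+x)^{-2}-0.97\big)$. Evaluating at a point where $\psi_*$ is attained gives $\psi_*\le1/0.97<1.04$.

By Taylor's formula,
$$\Theta_a=1-2X+2\int_{-X}^0\frac{X(1-X)+(\Lambda-1)(x+X)}{1+\Lambda}\,\psi(x)\,dx.$$
For real $c_1,c_2$ we have $|c_1+c_2\Lambda|\le\max(|c_1|,|c_2|)\,|1+\Lambda|$. So the fraction has modulus at most $(x+X)+\big(X(1-X)-2(x+X)\big)_+$. Therefore
$$|\Theta_a|\le2X-1+2.08\,\big(-X-\log(1-X)+X^2/4\big)<1.8.$$
This proves the claim.

**Conclusion.** By compactness, $\operatorname{Re}\Theta_b>2$ and $|\Theta_a|<1.9$ for $|\Lambda|\le\Lambda_0$ and $(\epsilon,L)$ near $(0,L_*)$. In the same region $|\operatorname{Im}\Theta_{a,b}|\le C|\operatorname{Im}\Lambda|$. Hence, when $A_0>0$,
$$\frac{|A_b|^2-|A_a|^2}{\epsilon^4}=2A_0\operatorname{Re}\big(\Lambda(\Theta_b-\Theta_a)\big)+|\Lambda|^2\big(|\Theta_b|^2-|\Theta_a|^2\big)\ge(0.39-C'A_0)|\Lambda|^2.$$
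Choose $L^*$ close to $L_*$. For $L$ in a compact subset of $(L_*,L^*)$ and $\epsilon$ small, we have $0<C'A_0<0.2$. Then $A_b\ne0$, $|T|<1$ for $\lambda\ne0$, and $\tau_2>0$. By Lemma 4, $L$ is stable. ∎
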